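\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,booktabs}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{model}{Model}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\soft}{soft}

\begin{document}
\title{Sharp Probabilistic Recovery Thresholds\\ for Sparsely Corrupted Signals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pope, Bracher, and Studer showed that $\ell_1$-minimization separates a random sparse signal from random sparse interference in fixed incoherent dictionaries, at sparsity levels within a logarithmic factor of the number $m$ of measurements. We remove this factor and determine the exact recovery threshold. The threshold holds for all real or complex tight frames of bounded redundancy with coherence $\mu\le c/\log m$, whether neither, one, or both supports are known. Below it, recovery fails with probability at most $e^{-c/\mu}$. The coherence condition and this exponent are optimal up to constants. In particular, spikes and sines and other deterministic frames have the phase transition of Gaussian matrices, as Monajemi \emph{et al.} observed experimentally. We also prove recovery at linear sparsity without tightness and without random phases.
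\end{abstract}

\section{Introduction}

We study the separation of two sparse vectors $x\in\F^{n_a}$ and $e\in\F^{n_b}$, where $\F=\mathbb R$ or $\mathbb C$, from the $m$ measurements
\begin{equation}\label{eq:model}
z=Ax+Be .
\end{equation}
The dictionaries $A$ and $B$ are fixed matrices over $\F$ with unit-norm columns. The term $Be$ describes interference such as impulse noise \cite{SKPB}. The supports $\cX$ of $x$ and $\cE$ of $e$ have sizes $n_x$ and $n_e$. They are drawn at random, and either may be revealed to the decoder.

The application usually dictates the dictionaries. One therefore wants guarantees in which only the coefficients are random, and in which $A$ and $B$ enter through computable quantities such as their coherence. Pope, Bracher, and Studer \cite{PBS} gave a family of such guarantees. For two maximally incoherent orthonormal bases and unknown supports, \cite[Thm.~6]{PBS} allows $n_x$ and $n_e$ of order $m/\log m$. Experiments suggest much more: such dictionaries appear to have exactly the recovery threshold of a Gaussian matrix \cite{MJGD}.

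\subsection{Contributions}

Theorem~\ref{thm:main} gives the exact threshold of weighted $\ell_1$-minimization for any fixed number of mutually incoherent tight frames. For such frames it settles the three cases of \cite{PBS} in which both supports are random (Cases 1c, 2d, and 3c). For example, let $A$ be the Fourier matrix, $B=I$, and $n_x=n_e\approx pm$. With unknown supports, recovery succeeds with high probability for $p<p_*\approx0.229$ and fails with high probability for $p>p_*$.

Theorem~\ref{thm:general} is non-asymptotic and needs neither tightness nor random phases. For dictionaries of bounded spectral norm it also gives linear sparsity.

Proposition~\ref{prop:sharp} shows that our coherence condition and failure probability are optimal up to constants. It also shows that the logarithm in \cite{PBS} is unavoidable when one support is arbitrary.

\subsection{Notation}

We work with $D=[D_1\ \cdots\ D_L]$, where $D_l\in\F^{m\times n_l}$, and observe $z=Ds$. Model \eqref{eq:model} is the case $L=2$, $s=(x,e)$. Put $N=\sum_l n_l\ge3$. The indices of block $l$ form the set $I_l$, and $S$ is the support of $s$, with $S_l=S\cap I_l$. In a formula about coordinate $j$, the letter $l$ denotes the block containing $j$. We write $v_l$ for the restriction of $v$ to $I_l$.

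The coherence $\mu$ is the largest modulus of an off-diagonal entry of $D^*D$. The symbol $\|\cdot\|$ denotes the Euclidean or spectral norm, and $\ip uv=\sum_j\bar u_jv_j$. A standard Gaussian $\zeta\in\F$ has $\E|\zeta|^2=1$. A uniform phase is uniform on $\{\omega\in\F:|\omega|=1\}$. Derivatives are taken over $\mathbb R$. Positive constants $c,C$ may change from line to line.

\subsection{Outline of the paper}

Section~\ref{sec:prior} reviews earlier work. Section~\ref{sec:main} states the results, Section~\ref{sec:disc} discusses their consequences and sharpness, and Section~\ref{sec:conc} lists what remains open. The appendices contain the proofs.

\section{Related Prior Work}\label{sec:prior}

\subsection{Coherence-based recovery guarantees}

Coherence bounds valid for all signals stop at sparsity of order $\sqrt m$; see \cite{SKPB}. With random supports and phases, Cand\`es and Romberg \cite{CR} reached order $m/\log m$ for spikes and sines. Tropp \cite{Tropp} treated general dictionaries, and \cite{PBS} adapted his analysis to pairs of dictionaries and to support knowledge. The condition $\mu\le c/\log N$ appears in the work of Cand\`es and Plan \cite{CP}, who allow sparsity of order $N/(\|D\|^2\log N)$. All these $\ell_1$ guarantees lose a logarithm. When both supports are known, only linear independence is needed, and Tropp \cite{Spikes} proved it for random spikes and sines at linear sparsity.

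Recently, Chen, Zhang, Ji, Dong, and Liu \cite{Chen} obtained $\ell_1$ recovery at linear sparsity on a random support, for all phases. Their matrix consists of a fixed fraction of \emph{randomly chosen} rows of a unitary matrix with entries $O(N^{-1/2})$. Their proof uses fresh random rows at every stage and does not locate the threshold.

\subsection{Sharp thresholds and universality}

The threshold for Gaussian matrices is the Donoho--Tanner curve; see \cite{DT,ALMT}. It extends to matrices with independent entries \cite{BLM,OT}. Sharp results for demixing randomly rotated components, given the norm of one component, appear in \cite{MT,ALMT}. The Gaussian threshold was observed numerically for partial Fourier and Hadamard matrices in \cite{DT}, and for many deterministic frames in \cite{MJGD}. Kabashima, Vehkaper\"a, and Chatterjee \cite{KVC} applied the non-rigorous replica method to unions of Haar bases. They predicted the Gaussian threshold for equal densities, and a different one otherwise.

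The closest rigorous universality result is due to Dudeja, Sen, and Lu \cite{DSL}. It concerns randomly signed deterministic matrices whose Gram powers are within $N^{-1/2+o(1)}$ of scalar matrices entrywise. It identifies the limiting empirical distribution of first-order iterates and of strongly convex regularized estimators. Related results on iterative algorithms appear in \cite{WZF,GJKP}. Empirical distributions do not decide exact recovery, because a dual certificate must satisfy every one of its constraints.

We use several ideas from this literature. Comparing an iterative algorithm with its Haar counterpart follows \cite{DSL}. Graph expansions like ours are used in \cite{WZF,GJKP}, and our Haar calculation uses the conditioning method of \cite{Bolt,RSF}. Repeated clipping of a residual appears in \cite{LV} and \cite{Chen}. The latter also exploits oddness and Gaussian concentration, and reaches all phases by a comparison inequality. The main new steps here are universality at each individual coordinate assuming only $\mu\to0$ (Lemma~\ref{lem:univ}), and a clipping argument that needs no randomness in the dictionary (Lemma~\ref{lem:clip}).

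\section{Main Results}\label{sec:main}

\begin{model}\label{mod:1}
The columns of $D$ have unit norm. The sets $S_l\subseteq I_l$ are independent, and each is uniform among the subsets of a prescribed size.
\end{model}

\begin{model}\label{mod:2}
Model~\ref{mod:1} holds along a sequence $m\to\infty$, with $L$ fixed, and:
\begin{itemize}
\item each $D_l$ is a tight frame, that is, $D_lD_l^*=(n_l/m)I$;
\item $n_l/m\to\alpha_l<\infty$ with $\sum_l\alpha_l>1$, and $|S_l|/n_l\to p_l\in(0,1)$;
\item given $S$, the nonzero entries of $s$ have independent uniform phases. Their magnitudes are arbitrary.
\end{itemize}
\end{model}

\subsection{The recovery threshold}

Fix weights $0\le a_l\le b_l\le\infty$ with $a_l<\infty$ and $b_l>0$, and consider
\begin{equation}\label{eq:bp}
\underset{\hat s}{\text{minimize}}\ \sum_l\bigl(a_l\|\hat s_{S_l}\|_1+b_l\|\hat s_{I_l\setminus S_l}\|_1\bigr)
\quad\text{subject to }D\hat s=z .
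\end{equation}
If $a_l=b_l$, the decoder does not need to know $S_l$. The choice $(a_l,b_l)=(0,\infty)$ confines block $l$ to its known support and does not penalize it.

For a standard Gaussian $\zeta$ and $u\ge0$, let
\[
\Lambda(u)=\max\{\Re\E[\bar\zeta w]:\ |w|\le1,\ \E|w|^2\le u\},
\]
where $w$ ranges over random variables. For $u>0$, a maximizer is $w=\zeta/\max(|\zeta|,t)$, with $t\ge0$ chosen so that $\E|w|^2=\min(u,1)$. The function $\Lambda$ is continuous, and $\Lambda(u)/\sqrt u\to1$ as $u\to0$. Define
\begin{equation}\label{eq:R}
R_l(q)=(1-p_l)\,b_l\,\Lambda\!\left(\frac{q-p_la_l^2}{(1-p_l)b_l^2}\right).
\end{equation}
For $b_l=\infty$ we use the limiting value $\sqrt{(1-p_l)(q-p_la_l^2)}$. Finally, put
\begin{equation}\label{eq:Theta}
\Theta=\inf_{q>\max_lp_la_l^2}\ \sum_l\alpha_l\left(1-\frac{R_l(q)^2}{q}\right).
\end{equation}

\begin{thm}\label{thm:main}
Assume Model~\ref{mod:2}.
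\begin{enumerate}
\item[(i)] Suppose $\Theta<1$. There is $c>0$, depending only on the numbers $\alpha_l,p_l,a_l,b_l$, with the following property. If $\mu\le c/\log m$, then for all large $m$ the vector $s$ is the unique solution of \eqref{eq:bp} with probability at least $1-e^{-c/\mu}$.
\item[(ii)] Suppose $\Theta>1$, $\mu\to0$, and $0<a_l\le b_l<\infty$ for at least one $l$. Then the probability that $s$ solves \eqref{eq:bp} is exponentially small in $m$.
\end{enumerate}
\end{thm}
\begin{IEEEproof}
The two parts are proved in Appendices~\ref{app:success} and~\ref{app:failure}.
\end{IEEEproof}

The special cases below involve the Donoho--Tanner function
\[
\psi(p)=\min_{t\ge0}\bigl\{p(1+t^2)+(1-p)\,\E(|\zeta|-t)_+^2\bigr\}.
\]

\subsection{Case 3c: No support-set knowledge}

\begin{cor}\label{cor:unknown}
For the objective $\|\hat x\|_1+\lambda\|\hat e\|_1$ with $\lambda>0$,
\[
\Theta\ge\alpha_1\psi(p_1)+\alpha_2\psi(p_2),
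\]
with equality for a suitable $\lambda=\lambda(p_1,p_2)$. If $p_1=p_2$, equality holds for $\lambda=1$.
\end{cor}

The program $(\mathrm{BP}^\star)$ of \cite{PBS} is the case $\lambda=1$. Its threshold for unequal densities is given by \eqref{eq:Theta} with all weights equal to one.

\subsection{Cases 2d and 1c: One or both supports known}

\begin{cor}\label{cor:known}
If $\cE$ is known and one minimizes $\|\hat x\|_1$ subject to $z=A\hat x+B_\cE\hat e_\cE$, then
$\Theta=\alpha_1\psi(p_1)+\alpha_2p_2$. If both supports are known, then $\Theta=\alpha_1p_1+\alpha_2p_2$. No phase assumption is needed on a component with known support.
\end{cor}

Appendix~\ref{app:rest} proves both corollaries. When both supports are known, failure for $\Theta>1$ follows by counting dimensions. The first program in Corollary~\ref{cor:known} is that of \cite{SKPB}. The variant in \cite{PBS} also penalizes $\|\hat e_\cE\|_1$, and Theorem~\ref{thm:main} covers it with $(a_2,b_2)=(1,\infty)$.

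\subsection{General dictionaries and arbitrary phases}

\begin{thm}\label{thm:general}
There are absolute constants $c,C>0$ such that the following holds. Assume Model~\ref{mod:1}, and put $\Delta=\|D\|^2$ and $p=\max_l|S_l|/n_l$. Suppose that either
\begin{enumerate}
\item[(a)] $p\Delta\log N\le c$ and $\mu\log N\le c$, or
\item[(b)] $p\Delta\log(2\Delta)\le c$ and $\mu\log N\le(2\Delta)^{-C}$.
\end{enumerate}
Then, with probability at least $1-2^Le^{-c/\mu}$,
\[
\|v_S\|_1\le\tfrac14\|v\|_1\quad\text{for all }v\in\ker D .
\]
On this event, unweighted $\ell_1$-minimization recovers every vector supported on $S$.
\end{thm}
\begin{IEEEproof}
The proof is in Appendix~\ref{app:general}.
\end{IEEEproof}

\section{Discussion of the Recovery Guarantees}\label{sec:disc}

\subsection{Impact of support-set knowledge}

Table~\ref{tab} compares our results with \cite{PBS} for two maximally incoherent orthonormal bases. With the best weights, a component of density $p_l$ costs $n_l\psi(p_l)$ measurements if its support is unknown, and $n_lp_l$ if it is known. The costs of the components add.

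\begin{table}[h]
\centering
\caption{Admissible ratio $p=n_x/m=n_e/m$. Numerical values are rounded.}\label{tab}
\begin{tabular}{lcccc}
\toprule
Known supports & Guarantee in \cite{PBS} & Exact threshold & Real & Complex\\
\midrule
neither & $O(1/\log m)$ & $2\psi(p)=1$ & $0.193$ & $0.229$\\
one & $O(1/\log m)$ & $\psi(p)+p=1$ & $0.325$ & $0.348$\\
both & $O(1/\log m)$ & $2p=1$ & $0.5$ & $0.5$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Sharpness of the assumptions}

Let $H_n$ be the orthogonal Walsh--Hadamard matrix of order $n$. If the columns of $D_S$ are dependent, then $z$ does not determine $s$ even when $S$ is known, and $s$ is not the unique solution of \eqref{eq:bp}.

\begin{prop}\label{prop:sharp}
Fix $p_1,p_2\in(0,1)$. There are $c,C>0$ such that the following holds as $m\to\infty$, where $m$ and $k$ are powers of two with $k^2\le m$.
\begin{enumerate}
\item[(a)] Let $A=I$ and $B=I_{m/k^2}\otimes H_{k^2}$, so that $\mu=1/k$. Under Model~\ref{mod:2}, the columns of $D_S$ are dependent with probability at least $e^{-C/\mu}$. If $k\le c\log m$, this probability tends to one.
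\item[(b)] Let $A=H_m$, $B=I$, and $k\le c\log m$. Let $\cX$ be uniform with $n_x/m\to p_1$. There is a fixed set $\cE$ of size $m/k$ for which the columns of $D_S$ are dependent with probability tending to one.
\end{enumerate}
\end{prop}

The proof is in Appendix~\ref{app:rest}. By (a), only the constants in Theorem~\ref{thm:main}(i) can be improved. By (b), the order $m/\log m$ that \cite{PBS} obtains for an arbitrary known $\cE$ is optimal when $n_x$ is proportional to $m$.

\subsection{No error component}

Take $L=1$ and $\mu=o(1/\log m)$. Theorem~\ref{thm:main} then places the transition of basis pursuit at
\[
m/N=\psi(|S|/N),
\]
which is the Gaussian curve. This covers equiangular tight frames and unions of mutually unbiased bases of bounded redundancy. It also covers a fixed fraction of random rows of a Fourier or Hadamard matrix, whose coherence is $O(\sqrt{\log m/m})$ with high probability. For these frames, and for coefficients with uniform phases over the field of the frame, it proves the observations of \cite{DT,MJGD}.

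Tightness cannot simply be omitted. For a direct sum of two tight frames, basis pursuit decouples, and the more redundant summand determines the threshold.

\subsection{Growing redundancy}

Suppose $\mu\le N^{-\gamma}$ for a fixed $\gamma>0$, and let $N$ be large. If $(2\Delta)^C\le N^{\gamma/2}$, the coherence condition of Theorem~\ref{thm:general}(b) holds. Otherwise $\log N\le(2C/\gamma)\log(2\Delta)$, and we can use part (a). In both cases it suffices that $p\Delta\log(2\Delta)\le c_\gamma$.

For a tight frame of any redundancy, this allows $|S|\le c_\gamma m/\log(2N/m)$ with arbitrary phases, which is the Gaussian order. It extends the guarantee of \cite{Chen} to deterministic matrices.

\section{Conclusions}\label{sec:conc}

For tight frames of coherence $o(1/\log m)$, the recovery threshold depends only on the field, the redundancies, the support densities, and the weights. Two questions remain open here. First, Theorem~\ref{thm:main} gives no explicit bound on how large $m$ must be, so the bounds of \cite{PBS}, which track three separate coherences, remain useful at finite size. Second, we do not know whether Theorem~\ref{thm:general}(b) holds under $\mu\log N\le c$, with $c$ independent of $\Delta$.

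\appendices

\section{Bounds on the Null Space}\label{app:null}

Throughout the appendices, $g\in\F^N$ is standard Gaussian and $\omega_j=g_j/|g_j|$. We realize Model~\ref{mod:2} by letting $S_l$ index the $|S_l|$ largest values of $|g_j|$ in $I_l$, and by giving $s_j$ the phase $\omega_j$.

We use Gaussian concentration and the following form of it \cite{Pisier}. For Lipschitz $F$ and $k\ge2$,
\begin{equation}\label{eq:poincare}
\|F(g)-\E F(g)\|_{L^k}\le C\sqrt k\,\bigl\|\,\|\nabla F(g)\|\,\bigr\|_{L^k}.
\end{equation}
Odd functions of $g$ have mean zero. The map $\soft_\tau(y)=(1-\tau/|y|)_+\,y$, applied entrywise, is odd and $1$-Lipschitz.

The first lemma turns a mean-square bound at each coordinate into a bound on the whole null space.

\begin{lem}\label{lem:clip}
There is an absolute constant $C_0$ with the following property. Let $D$ have unit-norm columns and $\|D\|^2\le\Delta$. For $K\ge1$ and $0<\kappa<1$, put $\varepsilon=(\kappa/(2K\Delta))^{C_0}$. Let $r:\F^N\to\F^N$ be odd and $K$-Lipschitz, and suppose
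\[
\max_j\|r_j(g)\|_{L^2}\le\varepsilon,\qquad \mu\log N\le\varepsilon .
\]
Then, with probability at least $1-e^{-\varepsilon/\mu}$, we have $|\ip{r(g)}v|\le\kappa\|v\|_1$ for all $v\in\ker D$.
\end{lem}

\begin{IEEEproof}
We may assume $\mu>0$. Put
\[
k=4\varepsilon/\mu\ge4\log N,\qquad \nu=1-\frac1{2\Delta},\qquad \tau=\frac\kappa{16\Delta}.
\]
By \eqref{eq:poincare}, $\|r_j\|_{L^k}\le C_1K\sqrt k$ for an absolute $C_1\ge1$. Let $T$ be the least integer with $C_1K\sqrt k\,\nu^T\le\kappa/6$. Then $\nu^{-T}\le CK\sqrt k/\kappa$. The thresholds
\[
\tau_t=\tau\bigl(\nu^{t/2}+\nu^{(T-t)/2}\bigr),\qquad 0\le t<T,
\]
have sum at most $\kappa/2$.

Let $\Psi=I-D^*D/\Delta$, and define $y^0=r$ and $y^{t+1}=\Psi\soft_{\tau_t}(y^t)$. Since $\|\Psi\|\le1$, every $y^t$ is an odd $K$-Lipschitz function of $g$. Since $\Psi v=v$ on $\ker D$,
\begin{equation}\label{eq:telescope}
|\ip rv|\le(\kappa/2+\|y^T\|_\infty)\|v\|_1\qquad(v\in\ker D).
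\end{equation}

To bound $y^T$, write $\Psi=(1-1/\Delta)I+Q$. The matrix $Q$ has zero diagonal, entries of modulus at most $\mu$, and rows of norm at most one. Put
\[
u_t=\max_j\|y^t_j\|_{L^4},\qquad U_t=k^{-1/2}\max_j\|y_j^t\|_{L^k}.
\]
The Jacobian of $\soft_{\tau_t}(y^t)$ has norm at most $K$, and its $j$th row vanishes where $|y_j^t|<\tau_t$. Hence, almost everywhere,
\[
\bigl\|\nabla(Q\soft_{\tau_t}(y^t))_i\bigr\|\le CK\Bigl(\sum_j|Q_{ij}|^2\mathbf 1_{\{|y_j^t|\ge\tau_t\}}\Bigr)^{1/2}\le\frac{CK}{\tau_t}Y_i,
\]
where
\[
Y_i=\Bigl(\sum_j|Q_{ij}|^2(|y_j^t|-\tau_t/2)_+^2\Bigr)^{1/2}.
\]
The function $Y_i$ is $\mu K$-Lipschitz. The inequality $(u-\tau_t/2)_+\le u^2/(2\tau_t)$ gives $\E Y_i\le u_t^2/(2\tau_t)$. Thus $\|Y_i\|_{L^k}\le u_t^2/(2\tau_t)+C\mu K\sqrt k$.

Apply \eqref{eq:poincare}, with exponents $4$ and $k$, to the odd function $(Q\soft_{\tau_t}(y^t))_i$. We obtain
\begin{gather*}
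u_{t+1}\le(1-1/\Delta)u_t+E_t,\qquad U_{t+1}\le(1-1/\Delta)U_t+E_t,\\
E_t=CK\left(\frac{u_t^2}{\tau_t^2}+\frac{\mu K\sqrt k}{\tau_t}\right).
\end{gather*}
Let $\beta=\tau^2/(C_2K\Delta)$. We claim that $u_t\le\beta\nu^t$ and $U_t\le C_1K\nu^t$, if first $C_2$ and then $C_0$ are chosen large enough. For $t=0$, interpolation between $L^2$ and $L^6$ gives $u_0\le C\varepsilon^{1/4}K^{3/4}\le\beta$. Suppose the claim holds at time $t$. Using $\tau_t\ge\tau\nu^{t/2}$ in the first term of $E_t$ and $\tau_t\ge\tau\nu^{T-t}$ in the second, we get
\[
E_t\le CK\nu^t\left(\frac{\beta^2}{\tau^2}+\frac{K^2\varepsilon}{\tau\kappa}\right)\le\frac{\beta\nu^t}{2\Delta}.
\]
This gives the claim at time $t+1$.

Consequently $\max_j\|y_j^T\|_{L^k}\le\kappa/6$. By Markov's inequality,
$\Prob\{\|y^T\|_\infty>\kappa/2\}\le N3^{-k}\le e^{-\varepsilon/\mu}$. Now use \eqref{eq:telescope}.
\end{IEEEproof}

The second lemma is a standard application of symmetrization and contraction.

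\begin{lem}\label{lem:select}
Let $D$ have unit-norm columns. Let $\cT\subseteq\{v\in\ker D:\|v\|_1\le1\}$ be nonempty and invariant under unimodular scalars. For $j$ in a set $J$, let $\delta_j$ be Bernoulli variables and $\omega_j$ uniform phases, all independent. For either choice of sign, $Z=\sup_{v\in\cT}\pm\sum_{j\in J}(\delta_j-\E\delta_j)|v_j|$ satisfies
\[
\E Z\le C\,\E\sup_{v\in\cT}\Re\sum_{j\in J}\delta_j\bar\omega_jv_j,\qquad
\Prob\{Z>\E Z+u\}\le e^{-u^2/(2\mu)}\quad(u>0).
\]
The first bound remains true if the $\delta_j$ on its right side are replaced by larger weights independent of the phases.
\end{lem}

\begin{IEEEproof}
Let $\epsilon_j,\epsilon_j'$ be independent signs. Symmetrization and the vector contraction inequality \cite{Maurer}, applied to the $1$-Lipschitz function $|\cdot|$, give
\[
\E Z\le2\,\E\sup_{\cT}\sum_j\epsilon_j\delta_j|v_j|
\le2\sqrt2\,\E\sup_{\cT}\sum_j\delta_j(\epsilon_j\Re v_j+\epsilon_j'\operatorname{Im}v_j).
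\]
By invariance of $\cT$, it suffices to bound the sum of real parts. The conditional mean of $\omega_j$ given $\operatorname{sign}\Re\omega_j$ is a fixed positive multiple of that sign, so Jensen's inequality gives the first bound. The expected supremum is even and convex in each weight, which gives the last assertion.

For $v\in\ker D$, the equation $D^*Dv=0$ implies $\|v\|_\infty\le\mu\|v\|_1$. Thus $\|v\|^2\le\mu$ on $\cT$, and $Z$ is a convex $\sqrt\mu$-Lipschitz function of $\delta\in[0,1]^J$. The tail bound is the concentration inequality for such functions \cite[Thm.~6.10]{BLMbook}.
\end{IEEEproof}

\section{Universality at Each Coordinate}\label{app:univ}

Fix $\alpha_1,\dots,\alpha_L$. Call a sequence of dictionaries \emph{admissible} if $D_lD_l^*=(n_l/m)I$, $n_l/m\to\alpha_l$, and the entries of $D^*D-I$ tend to zero uniformly. The matrix $P=(m/N)D^*D$ is the orthogonal projection onto $(\ker D)^\perp$. Its blocks satisfy
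\begin{equation}\label{eq:blocks}
P_{ll'}P_{l'l''}=(n_{l'}/N)P_{ll''}.
\end{equation}

A \emph{scheme} is a finite list of vectors $x^0=g,x^1,x^2,\dots$, built by rules that do not depend on $m$. Each rule is either $x^t=Px^{t'}$ with $t'<t$, or
\[
x_j^t=f_l(x_j^0,\dots,x_j^{t-1}).
\]
Here $f_l$ may depend on $t$, is $C^1$ with bounded derivative, and satisfies $f_l(\omega x)=\omega f_l(x)$ for $|\omega|=1$. Every vector of a scheme is an odd Lipschitz function of $g$, with a constant that depends only on the rules.

\begin{lem}\label{lem:univ}
For each vector $x$ of a scheme, $\E|x_j|^2$ converges uniformly over $j\in I_l$. The limit is the same for all $j\in I_l$ and all admissible sequences.
\end{lem}

We first treat sums over graphs. Take a connected directed multigraph with a root. Assign a block to each vertex, and a matrix $M^e\in\{P,I\}$ to each edge $e$. The \emph{value at $i$} is
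\begin{equation}\label{eq:value}
\sum_\pi\prod_{e=(u\to u')}M^e_{\pi(u)\pi(u')},
\end{equation}
where $\pi$ maps each vertex into its block and maps the root to $i$.

\begin{lem}\label{lem:graph}
If every vertex has equal in-degree and out-degree, then \eqref{eq:value} converges uniformly over $i$ in the block of the root. The limit depends only on the labelled graph and the $\alpha_l$.
\end{lem}

\begin{IEEEproof}
Call a sequence of $n_l\times n_{l'}$ matrices \emph{regular} if it equals $cP_{ll'}+c'I_{ll'}+E$, where $c,c'$ are fixed scalars and $\|E\|\to0$. By \eqref{eq:blocks}, products of regular sequences are regular. We prove the lemma more generally for regular edge matrices and for vertex weights that converge uniformly to constants. The limit may then also depend on these scalars and constants.

We use induction on the number of vertices. Loops can be absorbed into vertex weights, which settles the case of one vertex. Every regular matrix is a multiple of $I_{ll'}$ plus a regular matrix with uniformly vanishing entries. Expand each edge in this way. An identity edge is either zero or can be contracted. We may therefore assume that there are no loops and that all edge entries vanish uniformly.

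Suppose a set $W$ of at least two vertices has the following property:
\begin{equation}\label{eq:partition}
\text{every partition of $W$ into $k\ge2$ parts is crossed by at least $2k-1$ edges.}
\end{equation}
The Tutte--Nash-Williams theorem \cite{Diestel} provides two edge-disjoint spanning trees whenever all such partitions are crossed by at least $2(k-1)$ edges. So $W$ contains two such trees and at least one further edge. For vertices $u,u'\in W$, possibly equal, and unit vectors $y,y'$, it follows that
\begin{equation}\label{eq:trees}
\sum_{\pi\text{ on }W}|y_{\pi(u)}|\,|y'_{\pi(u')}|\prod_{e\text{ inside }W}|M^e_{\pi(e)}|=o(1),
\end{equation}
uniformly in $y,y'$. Indeed, bound the further edges by their largest entries, and separate the two trees by Cauchy--Schwarz. Each resulting sum of squares is bounded, as one sees by summing over leaves first, because all rows and columns have bounded norm.

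Every cut of our graph has positive even size. If no cut has size two, the whole vertex set satisfies \eqref{eq:partition}. Then \eqref{eq:trees}, with $u=u'$ the root and $y=y'$ the $i$th basis vector, shows that the value tends to zero.

Otherwise, take a minimal set $W$ that avoids the root and has two boundary edges. One of them enters $W$ and the other leaves it. Summing over the labels in $W$ replaces $W$ and these edges by one edge, with matrix $M^{\rm in}M^WM^{\rm out}$. If $|W|=1$, then $M^W$ is the diagonal matrix of vertex weights, which is regular. If $|W|\ge2$, every nonempty proper subset of $W$ has at least four boundary edges. This gives \eqref{eq:partition}, so $\|M^W\|\to0$ by \eqref{eq:trees}. In both cases the new edge is regular, and the induction hypothesis applies.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:univ}]
\emph{1) Polynomials.} A \emph{diagram} is a sum \eqref{eq:value} in which each vertex $u$ also carries a factor $g_{\pi(u)}^{k_u}\bar g_{\pi(u)}^{k_u'}$. The \emph{charge} of $u$ is
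\[
k_u-k_u'+\text{out-degree}(u)-\text{in-degree}(u).
\]
Over $\mathbb R$, charges are read modulo two. We require charge zero at every vertex other than the root, and call the charge of the root the charge of the diagram. A \emph{diagram polynomial} is a fixed finite linear combination of diagrams of one charge. We also allow diagrams in several independent Gaussian vectors, with charges counted in the same way.

Entrywise multiplication adds charges, and conjugation negates them. Applying $P$ to a diagram of charge one gives a diagram polynomial of charge one. By Wick's formula \cite{Janson}, integrating out a Gaussian vector replaces pairs of its factors by identity edges, and this preserves all charges.

Hence the expectation of a diagram of charge zero is a sum of values covered by Lemma~\ref{lem:graph}. Over $\mathbb R$ we first reorient the edges along an Euler tour, using that $P$ is symmetric. In particular, all even absolute moments of the entries of a diagram polynomial converge uniformly on each block, to limits independent of the admissible sequence.

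Call a vector $X$ \emph{approximable} with a given charge if, for every $k<\infty$ and $\varepsilon>0$, one diagram polynomial $Z$ of that charge satisfies
\[
\limsup_{m\to\infty}\max_j\|X_j-Z_j\|_{L^k}\le\varepsilon
\]
for every admissible sequence. It suffices to show that each $x^t$ is approximable with charge one. This is clear for $x^0$. Assume it for $x^0,\dots,x^{t-1}$.

\emph{2) Entrywise functions.} Let $f$ be continuous and of polynomial growth, with $f(\omega x)=\omega^df(x)$. For each $\varepsilon>0$ there is a polynomial $\tilde f$ in $x,\bar x$ with
$|f(x)-\tilde f(x)|\le\varepsilon e^{\|x\|}$ for all $x$. This classical fact follows from the Hahn--Banach theorem: if a finite measure $\nu$ annihilates all polynomials times $e^{-\|x\|}$, then the Fourier transform of $e^{-\|x\|}\nu$ is real analytic with zero Taylor series, so $\nu=0$.

Averaging over $\omega$, we may assume $\tilde f(\omega x)=\omega^d\tilde f(x)$. The coordinates of a scheme are uniformly subgaussian, so replacing $f$ by $\tilde f$ costs $O(\varepsilon)$ in $L^k$. By H\"older's inequality, we may then replace the arguments of $\tilde f$ by sufficiently accurate diagram polynomials. Thus $f(x^0,\dots,x^{t-1})$ is approximable with charge $d$. The function may depend on the block, so this handles the entrywise rule.

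\emph{3) The derivative of $Px^{t'}$.} Let $y=Px^{t'}$, and let $\dot y(g;\gamma)$ be its derivative in the direction of an independent standard Gaussian vector $\gamma$. By the chain rule, $\dot y$ is a finite sum of words $M_1\cdots M_n\gamma$. Each letter is $P$, or an entrywise map $u\mapsto Fu$ or $u\mapsto F\bar u$. The vectors $F$ are bounded continuous entrywise functions of earlier vectors, of charge zero and two respectively. By step 2, they are approximable.

We replace them by diagram polynomials one at a time, \emph{from left to right}. Suppose the prefix $R$ has already been replaced. Up to conjugation of $u$, we have $(Ru)_i=\sum_j\rho_{ij}u_j$, where the $\rho_{ij}$ are polynomials in $g$ of bounded degree. Since $R\gamma$ is a diagram polynomial, step 1 bounds
\[
\sum_j\E|\rho_{ij}|^2=\E|(R\gamma)_i|^2
\]
for large $m$ by a constant independent of the sequence. The suffix after the next multiplier $F$ is still unchanged, so its operator norm is bounded.

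Given $g$, the error at coordinate $i$ from replacing $F$ by $Z$ is Gaussian. Its $L^k$ norm is therefore at most
\begin{align*}
C\Bigl\|\sum_j|\rho_{ij}|^2|F_j-Z_j|^2\Bigr\|_{L^{k/2}}^{1/2}
&\le C\Bigl(\sum_j\|\rho_{ij}\|_{L^{2k}}^2\Bigr)^{1/2}\max_j\|F_j-Z_j\|_{L^{2k}}\\
&\le C'\max_j\|F_j-Z_j\|_{L^{2k}}.
\end{align*}
The last step uses the equivalence of moments for Gaussian polynomials of bounded degree \cite{Janson}. The constant $C'$ depends on the earlier replacements but not on $Z$, so the error can be made arbitrarily small. Hence $\dot y$ is approximable by diagram polynomials $Y(g;\gamma)$ of charge one.

\emph{4) Integration.} Let $g'$ be an independent copy of $g$. Put $g_\theta=g\sin\theta+g'\cos\theta$ and $\gamma_\theta=g\cos\theta-g'\sin\theta$. The pair $(g_\theta,\gamma_\theta)$ has the law of $(g,\gamma)$. Since $\E y=0$,
\[
y(g)=\int_0^{\pi/2}\E_{g'}\,\dot y(g_\theta;\gamma_\theta)\,d\theta .
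\]
Replacing $\dot y$ by $Y$ changes each coordinate in $L^k$ by at most $\pi/2$ times the error of step 3. By Wick's formula, the result is a diagram polynomial in $g$ of charge one. This completes the induction.
\end{IEEEproof}

\section{Haar Dictionaries}\label{app:haar}

In the \emph{Haar model}, $D_l=\sqrt{n_l/m}\,W_l^*$, where the $W_l:\F^m\to\F^{n_l}$ are independent Haar isometries, independent of $g$. Concentration on the sphere and the Borel--Cantelli lemma show that this sequence is almost surely admissible. By bounded convergence, Lemma~\ref{lem:univ} also holds when the expectation includes the $W_l$.

We call a random vector $\zeta_l\in\F^{n_l}$ \emph{typical} if the empirical law of $(g_j,\zeta_j)_{j\in I_l}$ converges in probability, in quadratic Wasserstein distance, to the law of two independent standard Gaussians.

\begin{lem}\label{lem:haar}
In the Haar model, let $v$ be a vector of a scheme and let $w=Pv$.
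\begin{enumerate}
\item[(a)] There are typical vectors $\zeta_l$ and random numbers $\sigma_l\in[0,1]$ with
\[
\frac{\ip{\zeta_l}{w_l}}{n_l}=\sqrt{1-\sigma_l^2}\,\frac{\|w\|}{\sqrt N},\qquad\sum_l\alpha_l\sigma_l^2\le1+o_P(1).
\]
\item[(b)] Let $q>0$. Let $f_l(g,\zeta)$ be bounded, almost everywhere continuous functions of two independent scalar standard Gaussians. Suppose
\[
\E|f_l|^2\le q,\qquad\E[\bar\zeta f_l]=\varrho_l\sqrt q\ge0,\qquad\sum_l\alpha_l(1-\varrho_l^2)\le1 .
\]
Then there is a random $\zeta\in\F^N$ such that the vector $y_j=f_l(g_j,\zeta_j)$ satisfies
\[
\Re\ip yv\ge-\sqrt{qN}\,\|Pv\|-o_P(N).
\]
\end{enumerate}
\end{lem}

\begin{IEEEproof}
Write $W_l=O_lJ$, where $O_l$ is Haar orthogonal or unitary and $J$ is the coordinate inclusion. Computing $v$ and $Pv$ takes a fixed number of adaptive queries $W_lh$ and $W_l^*u$. We reveal $O_l$ one dimension at a time. If it is known on a subspace $V_l$, then its restriction to $V_l^\perp$ is conditionally a Haar isometry onto $(O_lV_l)^\perp$.

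For a query $W_lh$, choose a unit vector $f\perp V_l$ with $Jh\in V_l+\F f$, and reveal $O_lf$. Let $\Gamma_l$ be the span of all these vectors $O_lf$. For a query $W_l^*u$, choose a unit vector $f'\perp O_lV_l$ with $u\in O_lV_l+\F f'$, and reveal $O_l^*f'$. Let $\Gamma_l'$ be the span of all these vectors $f'$. The spaces $\Gamma_l$ and $\Gamma_l'$ are nonzero and orthogonal, and their sum contains $v_l$ and $w_l$.

Each revealed vector is conditionally uniform on the unit sphere of a subspace of bounded codimension. We can therefore realize it as $\xi/\sqrt{n_l}$ plus an error of norm $o_P(1)$, with $\xi$ a fresh standard Gaussian vector. These vectors $\xi$ are independent of one another and of $g$. For a query of the second kind, $D_lf'=J^*\xi/\sqrt m+o_P(1)$. The law of large numbers now gives two facts, uniformly over the vectors involved:
\begin{itemize}
\item every $\zeta_l\in\Gamma_l$ of norm $\sqrt{n_l}$ is typical;
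\item for unit vectors $u_l\in\Gamma_l'$, the Gram matrix of $D_1u_1,\dots,D_Lu_L$ is $I+o_P(1)$.
\end{itemize}

(a) Write $w=D^*h$. By tightness, $\|w_l\|^2/n_l=\|h\|^2/m=\|w\|^2/N$. Decompose
\[
w_l=\|w_l\|\Bigl(\sqrt{1-\sigma_l^2}\,\zeta_l/\sqrt{n_l}+\sigma_lu_l\Bigr)
\]
with $\zeta_l,u_l$ as above, taking $\sigma_l=0$ if $w=0$. This gives the identity. Moreover $\ip h{D_lu_l}=\sigma_l\sqrt{n_l/m}\,\|h\|$, so Bessel's inequality gives the bound.

(b) Choose $\sigma_l\in[\sqrt{1-\varrho_l^2},1]$ with $\sum_l\alpha_l\sigma_l^2=1$. Decompose $v_l=\beta_l\zeta_l/\sqrt{n_l}+\beta_l'u_l$, where $\beta_l,\beta_l'\ge0$ are $O_P(\sqrt N)$. Since $\zeta_l$ is typical and orthogonal to $u_l$,
\begin{equation}\label{eq:ylower}
\Re\ip{y_l}{v_l}\ge\sqrt{n_lq}\,(\varrho_l\beta_l-\sigma_l\beta_l')-o_P(N).
\end{equation}
Put $h=-\sqrt{mq}\sum_l\sigma_l\sqrt{\alpha_l}\,D_lu_l$ and $\tilde w=D^*h$. Then
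\[
\|\tilde w_l\|^2=n_lq+o_P(N),\qquad\ip{\tilde w_l}{u_l}=-\sigma_l\sqrt{n_lq}+o_P(\sqrt N).
\]
It follows that
\[
\Re\ip{\tilde w_l}{v_l}\le\sqrt{n_lq}\,\Bigl(\sqrt{1-\sigma_l^2}\,\beta_l-\sigma_l\beta_l'\Bigr)+o_P(N).
\]
Since $\sqrt{1-\sigma_l^2}\le\varrho_l$, comparison with \eqref{eq:ylower} gives $\Re\ip yv\ge\Re\ip{\tilde w}v-o_P(N)$. Finally $\ip{\tilde w}v=\ip{\tilde w}{Pv}$, and Cauchy--Schwarz completes the proof.
\end{IEEEproof}

\section{Recovery Below the Threshold}\label{app:success}

For a set $U$ of indices, define
\[
F_U(v)=\sum_{j\in U}a_l\Re(\bar\omega_jv_j)+\sum_{j\notin U}b_l|v_j| .
\]
The objective of \eqref{eq:bp} at $s+v$ exceeds its value at $s$ by at least $F_S(v)$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
F_S(v)>0\quad\text{for all }v\in\ker D\setminus\{0\}.
\end{equation}

\subsection{A search for a dual certificate}

Fix $0<\kappa<1$, finite radii $\tilde b_l>0$, and levels $0<\theta_l<\theta_l'$. Let $\chi_l$ be a smooth function with values in $[0,1]$, equal to zero on $[0,\theta_l]$ and to one on $[\theta_l',\infty)$. Put
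\[
\chi_j=\chi_l(|g_j|),\qquad\mathsf c_j=\chi_ja_l\omega_j,\qquad\rho_j=(1-\chi_j)\tilde b_l+\chi_j\kappa .
\]
The disc with center $\mathsf c_j$ and radius $\rho_j$ is a smoothed version of the $j$th constraint on a dual certificate.

Let $\mathsf h$ vanish on $(-\infty,0]$, with $\mathsf h''(u)=\min(u_+/\kappa,1)$. Define
\[
\varphi_j(u)=\mathsf h(|u-\mathsf c_j|-\rho_j),\qquad\Phi(w)=\sum_j\varphi_j(w_j).
\]
Each $\varphi_j$ is nonnegative and $C^2$, vanishes on the disc, and has Hessian between $0$ and $I$. Since $u_+-\kappa\le\mathsf h'(u)\le u_+$,
\begin{equation}\label{eq:disc}
|u-\nabla\varphi_j(u)-\mathsf c_j|\le\rho_j+\kappa .
\end{equation}
We run gradient descent in the range of $P$:
\begin{equation}\label{eq:gd}
w^0=0,\qquad r^t=\nabla\Phi(w^t),\qquad w^{t+1}=w^t-Pr^t .
\end{equation}
Any fixed number of steps forms a scheme. The Hessian bound and $\Phi\ge0$ give
\begin{equation}\label{eq:descent}
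\Phi(w^{t+1})\le\Phi(w^t)-\tfrac12\|Pr^t\|^2,\qquad\|r^t\|^2\le2\Phi(w^t).
\end{equation}

\begin{lem}\label{lem:approx}
Let all weights be finite and let $0<\eta<\min_lb_l$. Suppose that \eqref{eq:Theta} is less than one when $p_l$ is replaced by $\Prob\{|\zeta|>\theta_l\}$ and $b_l$ by $b_l-\eta$. Put $V=\{j:|g_j|>\theta_l\}$ and $V'=\{j:|g_j|>\theta_l'\}$. For each $\kappa\in(0,1)$ there is $c>0$ such that, if $\mu\log N\le c$ and $m$ is large, then with probability at least $1-e^{-c/\mu}$,
\[
F_U(v)\ge\eta\|v_{V^c}\|_1-3\kappa\|v\|_1\quad\text{for all }U\subseteq V'\text{ and }v\in\ker D .
\]
\end{lem}

\begin{IEEEproof}
Run \eqref{eq:gd} with $\tilde b_l=b_l-\eta$. Let $w^{\rm av}$ and $r^{\rm av}$ be the averages of $w^t$ and $r^t$ over $0\le t<T$. We verify the hypotheses of Lemma~\ref{lem:clip} for the odd function $r^{\rm av}$.

\emph{1) A Lipschitz bound independent of $T$.} Let dots denote derivatives with respect to $g$ in a direction $\gamma$. Differentiation gives $\dot r^t=M_t(\dot w^t-d^t)$, where $M_t$ is the Hessian of $\Phi$ at $w^t$ and
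\[
d_j^t=\dot{\mathsf c}_j+\dot\rho_j\,\frac{w_j^t-\mathsf c_j}{|w_j^t-\mathsf c_j|}.
\]
The quotient may be taken as zero at the center, where the Hessian vanishes. We have $\|d^t\|\le K\|\gamma\|$, with $K\ge1$ independent of $t$ and $m$. Since $0\preceq M_t\preceq I$, we also have $\Re\ip{\dot w^t-d^t}{\dot r^t}\ge\|\dot r^t\|^2$. Hence
\[
\|\dot w^{t+1}\|^2\le\|\dot w^t-\dot r^t\|^2\le\|\dot w^t\|^2-\tfrac12\|\dot r^t\|^2+2K^2\|\gamma\|^2 .
\]
Summing gives $T^{-1}\sum_{t<T}\|\dot r^t\|^2\le4K^2\|\gamma\|^2$. Thus $r^{\rm av}$ is $2K$-Lipschitz.

\emph{2) The residual is small.} We first work in the Haar model. By \eqref{eq:descent}, $\sum_t\|Pr^t\|^2\le2\Phi(0)\le CN$. So $\|Pr^{\rm av}\|^2\le CN/T$. Expanding $\|w^{t+1}\|^2$ and summing gives
\[
\sum_{t<T}\Re\ip{w^t}{r^t}\le\tfrac12\sum_{t<T}\|Pr^t\|^2\le CN .
\]
If $\Phi(y)=0$, convexity gives $\Phi(w^t)\le\Re\ip{w^t-y}{r^t}$. For every such $y$, therefore,
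\begin{equation}\label{eq:residual}
\tfrac12\|r^{\rm av}\|^2\le\frac1T\sum_{t<T}\Phi(w^t)\le\frac{CN}T-\Re\ip y{r^{\rm av}} .
\end{equation}

Choose $q$ at which the modified sum in \eqref{eq:Theta} is less than one. For $|g|>\theta_l$, let $f_l(g,\zeta)$ be the center $\chi_l(|g|)a_lg/|g|$. For $|g|\le\theta_l$, let it be $\tilde b_l$ times the maximizer for $\Lambda$ in the modified formula \eqref{eq:R}. Then $\E|f_l|^2\le q$, and $\E[\bar\zeta f_l]$ is the modified $R_l(q)$. The values of $f_l$ lie in the discs.

Lemma~\ref{lem:haar}(b) and \eqref{eq:residual} now give $\|r^{\rm av}\|^2/N\le C/\sqrt T+o_P(1)$. The left side is bounded by \eqref{eq:descent}, so the estimate also holds in expectation. By Lemma~\ref{lem:univ}, every admissible sequence satisfies
\[
\limsup_{m\to\infty}\max_j\E|r_j^{\rm av}|^2\le C/\sqrt T .
\]

\emph{3) Conclusion.} Return to the given dictionaries, for which $\|D\|^2=N/m$ is bounded. For a large fixed $T$, Lemma~\ref{lem:clip} gives $|\ip{r^{\rm av}}v|\le\kappa\|v\|_1$ on $\ker D$, with the stated probability. Since $w^{\rm av}\perp\ker D$, the same bound holds for $y=w^{\rm av}-r^{\rm av}$.

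Averaging \eqref{eq:disc} gives $|y_j-\mathsf c_j|\le\rho_j+\kappa$. Consequently,
\[
|y_j-a_l\omega_j|\le2\kappa\ \text{ on }V',\qquad|y_j|\le b_l-\eta+\kappa\ \text{ on }V^c,\qquad|y_j|\le b_l+2\kappa\ \text{ for all }j .
\]
Comparing term by term, $F_U(v)\ge\Re\ip yv+\eta\|v_{V^c}\|_1-2\kappa\|v\|_1$. The lemma follows.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:main}(i)}

Assume first that $0<a_l\le b_l<\infty$ for all $l$. For small $\xi>0$ and $k=1,\dots,4$, choose $\theta_{l,k}$ with $\Prob\{|\zeta|>\theta_{l,k}\}=p_l+k\xi$. The sets $V_k=\{j:|g_j|>\theta_{l,k}\}$ increase with $k$.

We have $S\subseteq V_1$ except with probability $e^{-cm}$. This is negligible, because the Welch bound $\mu^2\ge(N-m)/(m(N-1))$ gives $1/\mu=O(\sqrt m)$.

By continuity of \eqref{eq:R}, we can fix $\xi,\eta>0$ so that Lemma~\ref{lem:approx} applies to both $(V',V)=(V_1,V_2)$ and $(V',V)=(V_3,V_4)$. For each fixed $\kappa$, except with probability $Ce^{-c/\mu}$, all $v\in\ker D$ then satisfy
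\begin{align}
F_S(v)&\ge\eta\|v_{V_2^c}\|_1-3\kappa\|v\|_1,\label{eq:first}\\
F_{V_3}(v)&\ge-3\kappa\|v\|_1.\label{eq:second}
\end{align}
We use \eqref{eq:second} to bound $\|v_{V_2^c}\|_1$ from below.

For $0<\vartheta\le\xi/4$, let
\[
\cT=\{v\in\ker D:\ \|v\|_1=1,\ \|v_{V_3^c}\|_1\le\vartheta\}.
\]
Condition on $V_3$. By Markov's inequality, the conditional probability that \eqref{eq:second} fails is at most $\kappa/\max_la_l$, except on a set of $V_3$ of probability $C_\kappa e^{-c/\mu}$. Fix $V_3$ outside that set, and suppose $\cT$ is nonempty. Applying \eqref{eq:second} to $-v$ gives
\[
\E\Bigl[\,\sup_{v\in\cT}\sum_{j\in V_3}a_l\Re(\bar\omega_jv_j)\Bigm|V_3\Bigr]\le\vartheta\max_lb_l+4\kappa .
\]
The variables $\delta_j=\mathbf 1_{\{j\notin V_2\}}$, for $j\in V_3$, are conditionally independent of one another and of the phases. Their means are at least $\xi$. Choose $\vartheta$, and then $\kappa<\eta\vartheta/3$, so small that Lemma~\ref{lem:select} bounds the conditional mean of
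\[
Z=\sup_{v\in\cT}\sum_{j\in V_3}(\E\delta_j-\delta_j)|v_j|
\]
by $\xi/8$. Then $Z\le\xi/4$ except with probability $e^{-c/\mu}$. On this event every $v\in\cT$ satisfies
\[
\|v_{V_2^c}\|_1\ge\xi(1-\vartheta)-\xi/4\ge\vartheta .
\]
A null vector outside $\cT$ with $\|v\|_1=1$ satisfies the same bound, because $V_3^c\subseteq V_2^c$. So \eqref{eq:first} gives $F_S(v)\ge(\eta\vartheta-3\kappa)\|v\|_1$, which proves \eqref{eq:goal}. Since $\mu\to0$, decreasing $c$ absorbs the constant factors in the failure probability.

For general weights, replace each $b_l=\infty$ by a large finite number and each $a_l=0$ by a small positive number. By continuity, we can keep $\Theta<1$. Apply the case just proved twice: once to $g$, and once to $g$ with its sign reversed on the blocks where $a_l$ was zero. Averaging the two inequalities \eqref{eq:goal} cancels the artificial weights $a_l$. Restoring $b_l=\infty$ can only increase $F_S$. \hfill$\blacksquare$

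\section{Failure Above the Threshold}\label{app:failure}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}(ii)]
Suppose, to the contrary, that $s$ solves \eqref{eq:bp} with probability $e^{-o(m)}$ along a subsequence. We show that $\Theta\le1$.

When $s$ is a solution, the optimality conditions give $w^\star=D^*h$ with $w_j^\star=a_l\omega_j$ on $S$ and $|w_j^\star|\le b_l$ off $S$. Let $b$ be the weight $b_l$ of a block with $0<a_l\le b_l<\infty$. By tightness, $\|w^\star\|^2\le b^2N$.

Fix a large integer $T$. Run \eqref{eq:gd} with $\kappa=1/T$, $\tilde b_l=b_l$, and levels given by
\[
\Prob\{|\zeta|>\theta_l\}=p_l-1/T,\qquad\Prob\{|\zeta|>\theta_l'\}=p_l-2/T .
\]
On blocks with $b_l=\infty$, use instead the penalty
\[
\varphi_j(u)=\chi_j\Bigl(\sqrt{1+|u-a_l\omega_j|^2}-1\Bigr).
\]
It is convex, the iteration is still a scheme, and \eqref{eq:descent} still holds.

Except with exponentially small probability, $S$ contains every $j$ with $|g_j|>\theta_l$. In that case $\Phi(w^\star)=0$, because $a_l\le b_l$. Convexity and \eqref{eq:descent} then give
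\[
\|w^{t+1}-w^\star\|^2\le\|w^t-w^\star\|^2-2\Phi(w^{t+1}).
\]
As $\Phi(w^t)$ is nonincreasing, we get $\|w^T\|\le2b\sqrt N$ and $\|r^T\|^2\le b^2N/T$.

Thus $Y=\|w^T\|+\sqrt T\|r^T\|$ is at most $3b\sqrt N$ with probability at least $e^{-o(m)}$. Its Lipschitz constant in $g$ does not depend on $m$. Gaussian concentration therefore forces $\E Y^2\le10b^2N$ for large $m$ in the subsequence. By Lemma~\ref{lem:univ} and Markov's inequality, the Haar model satisfies
\begin{equation}\label{eq:haarfeasible}
\|w^T\|^2+T\|r^T\|^2\le20b^2N
\end{equation}
with probability at least $1/3$ for large $m$.

Apply Lemma~\ref{lem:haar}(a) to $w^T=P(-\sum_{t<T}r^t)$. For each $T$, choose $m\ge T$ and a realization for which \eqref{eq:haarfeasible} holds and all errors in that lemma, including the Wasserstein distances, are at most $1/T$. Let $T\to\infty$ along a subsequence on which $\|w^T\|^2/N$ tends to some $q$, each $\sigma_l$ converges, and the empirical law of $(g_j,\zeta_j,w_j^T)_{j\in I_l}$ converges weakly for each $l$.

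In block $l$, call the limiting triple $(g,\zeta,w)$. Then $g$ and $\zeta$ are independent standard Gaussians, and
\begin{equation}\label{eq:limit}
\E|w|^2\le q,\qquad\Re\E[\bar\zeta w]=\sqrt{q(1-\sigma_l^2)},\qquad\sum_l\alpha_l\sigma_l^2\le1 .
\end{equation}
The correlation passes to the limit because the empirical laws of $|\zeta_j|^2$ are uniformly integrable and those of $w_j^T$ have bounded second moments.

By \eqref{eq:haarfeasible}, $\|r^T\|^2/N\to0$. Let $G$ be the event that $|g|$ exceeds its upper $p_l$-quantile. By \eqref{eq:disc}, or by the form of the second penalty, we have almost surely $w=a_lg/|g|$ on $G$ and $|w|\le b_l$ off $G$. In particular, $q\ge\max_lp_la_l^2>0$.

By independence, $G$ contributes nothing to $\E[\bar\zeta w]$. Conditionally on $G^c$, the variable $\zeta$ is standard Gaussian and the second moment of $w$ is at most $(q-p_la_l^2)/(1-p_l)$. Hence $\Re\E[\bar\zeta w]\le R_l(q)$. Now \eqref{eq:limit} gives
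\[
\sum_l\alpha_l\bigl(1-R_l(q)^2/q\bigr)\le\sum_l\alpha_l\sigma_l^2\le1 .
\]
Thus $\Theta\le1$, where we use continuity if $q=\max_lp_la_l^2$. This is a contradiction.
\end{IEEEproof}

\section{General Dictionaries}\label{app:general}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:general}]
Let $p_0$ be the largest value of $p$ allowed by (a) or (b), whichever is assumed. Choose $\theta$ with $\Prob\{|\zeta|>\theta\}=p_0$, and let $S'=\{j:|g_j|>\theta\}$.

Let $\chi$ rise linearly from $0$ to $1$ on $[\theta-1/\theta,\theta]$ and be constant on either side. Put $\xi_j=\chi(|g_j|)\omega_j$. Gaussian tail estimates give $\Prob\{\xi_j\ne0\}\le Cp_0$. With $\cT=\{v\in\ker D:\|v\|_1\le1\}$, Lemma~\ref{lem:select} yields
\begin{equation}\label{eq:width}
\E\sup_{v\in\cT}\|v_{S'}\|_1\le p_0+C\,\E\sup_{v\in\cT}|\ip\xi v| .
\end{equation}
Fix a small absolute constant $\kappa$. We show that the last expectation is at most $3\kappa$.

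Let $y=(I-D^*D)\xi$, so that $\ip yv=\ip\xi v$ on $\ker D$. The rows of $I-D^*D$ have squared norm at most $\Delta$ and entries of modulus at most $\mu$. Bernstein's inequality gives, with an absolute $c_1>0$,
\begin{equation}\label{eq:bernstein}
\Prob\{|y_j|>u\}\le4\exp\Bigl(-\frac{c_1u^2}{p_0\Delta+\mu u}\Bigr).
\end{equation}
In case (a), it follows that $\E\|y\|_\infty\le C(\sqrt{p_0\Delta\log N}+\mu\log N)\le\kappa$ when $c$ is small.

In case (b), let $r=\soft_\kappa(y)$, and let $c$ denote the constant in the statement. The function $r$ is odd. Its Lipschitz constant is $O(\Delta\theta)$, hence at most $K=C_3\Delta^2/\sqrt c$ for an absolute $C_3$. If $\mu\le p_0\Delta$, integrating \eqref{eq:bernstein} gives
\[
\|r_j\|_{L^2}\le C_4(2\Delta)^{-c_2\kappa^2/c},
\]
with $C_4,c_2$ absolute. For small enough $c$, this is at most $\varepsilon=(\kappa/(2K\Delta))^{C_0}$ for all $\Delta\ge1$. Next choose the exponent $C$ in (b) so large that $\mu\le p_0\Delta$, $\mu\log N\le\varepsilon$, and $e^{-\varepsilon/\mu}\le\kappa$.

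By Lemma~\ref{lem:clip} and $\|y-r\|_\infty\le\kappa$, we have $\sup_{\cT}|\ip\xi v|\le2\kappa$ with probability at least $1-\kappa$. This supremum never exceeds one, so its mean is at most $3\kappa$.

In both cases we can make \eqref{eq:width} at most $1/8$. The concentration argument of Lemma~\ref{lem:select} then gives
\[
\Prob\Bigl\{\sup_{v\in\cT}\|v_{S'}\|_1>\tfrac14\Bigr\}\le e^{-1/(128\mu)} .
\]
This event is increasing in $S'$. A binomial variable is at least the integer part of its mean with probability at least $1/2$. So, with probability at least $2^{-L}$, the set $S'$ has at least $|S_l|$ elements in every block. Conditioning on these cardinalities shows that the failure probability for $S$ is at most $2^L$ times that for $S'$.

Finally, if $s$ is supported on $S$ and $v\in\ker D$, then $\|s+v\|_1-\|s\|_1\ge\|v\|_1-2\|v_S\|_1\ge\|v\|_1/2$.
\end{IEEEproof}

\section{Special Cases and Counterexamples}\label{app:rest}

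\begin{IEEEproof}[Proof of Corollaries~\ref{cor:unknown} and~\ref{cor:known}]
Let $a_l=b_l=1$. Take an event $G$ of probability $p_l$, a uniform phase $\omega$, and a standard Gaussian $\zeta$, all independent. Minimize $\E|\zeta-tw|^2$ over $t\ge0$ and over random variables with $w=\omega$ on $G$ and $|w|\le1$ off $G$. Minimizing first over $w$ gives $\psi(p_l)$. Minimizing first over $t$ gives $\inf_q(1-R_l(q)^2/q)$. The two values agree, and the infimum is attained at some $q_l>p_l$.

Multiplying both weights of a block by $\lambda$ rescales $q$ by $\lambda^2$. Hence the two terms of \eqref{eq:Theta} are minimized at the same $q$ when $\lambda^2=q_1/q_2$. This proves Corollary~\ref{cor:unknown}.

For $(a_l,b_l)=(0,\infty)$, we have $1-R_l(q)^2/q=p_l$ for every $q$. Whether recovery succeeds does not depend on the values of $s$ in such a block. This proves Corollary~\ref{cor:known}.
\end{IEEEproof}

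\begin{IEEEproof}[Proof of Proposition~\ref{prop:sharp}]
Index each Walsh--Hadamard matrix by a binary vector space. With probability tending to one, a uniform support of limiting density $p$ can be coupled to contain a Bernoulli set of density $p/2$.

(a) A subspace $V$ with $k$ elements satisfies $H_{k^2}\mathbf 1_V=\mathbf 1_{V^\perp}$. Each of the $m/k^2$ diagonal blocks therefore gives a null vector with $k$ nonzero entries in each dictionary. For large $m$, a given one is supported in $S$ with probability at least $(p_1p_2/4)^k$. If $k\le c\log m$, this number is at least $m^{-1/2}$. The corresponding events for the Bernoulli sets are independent, so one of them occurs with probability tending to one.

(b) Let $\cE$ be a subspace of index $k$. The transform of the indicator of any coset of $\cE^\perp$ is supported on $\cE$. There are $m/k$ disjoint cosets, each of size $k$. Since $(p_1/2)^k\ge m^{-1/2}$, the set $\cX$ contains one of them with probability tending to one.
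\end{IEEEproof}

\begin{thebibliography}{99}
\bibitem{PBS} G.~Pope, A.~Bracher, and C.~Studer, ``Probabilistic recovery guarantees for sparsely corrupted signals,'' \emph{IEEE Trans. Inf. Theory}, vol.~59, 2013; arXiv:1203.6001.
\bibitem{SKPB} C.~Studer, P.~Kuppinger, G.~Pope, and H.~B\"olcskei, ``Recovery of sparsely corrupted signals,'' \emph{IEEE Trans. Inf. Theory}, vol.~58, 2012.
\bibitem{MJGD} H.~Monajemi, S.~Jafarpour, M.~Gavish, Stat 330/CME 362 Collaboration, and D.~L. Donoho, ``Deterministic matrices matching the compressed sensing phase transitions of Gaussian random matrices,'' \emph{Proc. Natl. Acad. Sci. USA}, vol.~110, 2013.
\bibitem{CR} E.~J. Cand\`es and J.~Romberg, ``Quantitative robust uncertainty principles and optimally sparse decompositions,'' \emph{Found. Comput. Math.}, vol.~6, 2006.
\bibitem{Tropp} J.~A. Tropp, ``On the conditioning of random subdictionaries,'' \emph{Appl. Comput. Harmon. Anal.}, vol.~25, 2008.
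\bibitem{CP} E.~J. Cand\`es and Y.~Plan, ``Near-ideal model selection by $\ell_1$ minimization,'' \emph{Ann. Statist.}, vol.~37, 2009.
\bibitem{Spikes} J.~A. Tropp, ``On the linear independence of spikes and sines,'' \emph{J. Fourier Anal. Appl.}, vol.~14, 2008.
\bibitem{Chen} Z.~Chen, Y.~Zhang, Y.~Ji, Z.~Dong, and W.~Liu, ``A linear sparsity guarantee on random supports for subsampled unitary matrices,'' arXiv:2612.01557, 2026.
\bibitem{DT} D.~L. Donoho and J.~Tanner, ``Observed universality of phase transitions in high-dimensional geometry, with implications for modern data analysis and signal processing,'' \emph{Phil. Trans. R. Soc. A}, vol.~367, 2009.
\bibitem{ALMT} D.~Amelunxen, M.~Lotz, M.~B. McCoy, and J.~A. Tropp, ``Living on the edge: Phase transitions in convex programs with random data,'' \emph{Inf. Inference}, vol.~3, 2014.
\bibitem{BLM} M.~Bayati, M.~Lelarge, and A.~Montanari, ``Universality in polytope phase transitions and message passing algorithms,'' \emph{Ann. Appl. Probab.}, vol.~25, 2015.
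\bibitem{OT} S.~Oymak and J.~A. Tropp, ``Universality laws for randomized dimension reduction, with applications,'' arXiv:1511.09433.
\bibitem{MT} M.~B. McCoy and J.~A. Tropp, ``Sharp recovery bounds for convex demixing, with applications,'' arXiv:1205.1580.
\bibitem{KVC} Y.~Kabashima, M.~Vehkaper\"a, and S.~Chatterjee, ``Typical $l_1$-recovery limit of sparse vectors represented by concatenations of random orthogonal matrices,'' arXiv:1208.4696.
\bibitem{DSL} R.~Dudeja, S.~Sen, and Y.~M. Lu, ``Spectral universality of regularized linear regression with nearly deterministic sensing matrices,'' arXiv:2208.02753.
\bibitem{WZF} T.~Wang, X.~Zhong, and Z.~Fan, ``Universality of approximate message passing algorithms and tensor networks,'' arXiv:2206.13037.
\bibitem{GJKP} N.~Gorini, C.~Jones, D.~Kunisky, and L.~Pesenti, ``Universality of first-order methods on random and deterministic matrices,'' arXiv:2604.11729, 2026.
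\bibitem{Bolt} E.~Bolthausen, ``An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model,'' \emph{Commun. Math. Phys.}, vol.~325, 2014.
\bibitem{RSF} S.~Rangan, P.~Schniter, and A.~K. Fletcher, ``Vector approximate message passing,'' \emph{IEEE Trans. Inf. Theory}, vol.~65, 2019.
\bibitem{LV} Y.~Lyubarskii and R.~Vershynin, ``Uncertainty principles and vector quantization,'' \emph{IEEE Trans. Inf. Theory}, vol.~56, 2010.
\bibitem{Pisier} G.~Pisier, ``Probabilistic methods in the geometry of Banach spaces,'' in \emph{Probability and Analysis}, Lecture Notes in Math., vol.~1206. Springer, 1986.
\bibitem{Maurer} A.~Maurer, ``A vector-contraction inequality for Rademacher complexities,'' in \emph{Proc. Algorithmic Learning Theory}, 2016.
\bibitem{BLMbook} S.~Boucheron, G.~Lugosi, and P.~Massart, \emph{Concentration Inequalities}. Oxford Univ. Press, 2013.
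\bibitem{Diestel} R.~Diestel, \emph{Graph Theory}, 5th ed. Springer, 2017, Sec.~2.4.
\bibitem{Janson} S.~Janson, \emph{Gaussian Hilbert Spaces}. Cambridge Univ. Press, 1997.
\end{thebibliography}

\end{document}
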